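\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\mathsf{l}}
\newcommand{\rc}{\mathsf{r}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\HH}{\mathrm{HH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\rul}{\mathrm{rul}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\cls}[1]{\llbracket #1\rrbracket}

\theoremstyle{definition}
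\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\title[Fukaya Category and the HOMFLYPT Skein Algebra]{Topological Fukaya Category and the HOMFLYPT Skein Algebra of a Surface with Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the HOMFLYPT skein algebra of a compact oriented surface with non-empty boundary is the unipotent part of the Hall algebra of its $\Z/2$-graded Fukaya category over a finite field. This establishes, for all such surfaces, the relation between skein algebras and Hall algebras proposed by Morton--Samuelson and Cooper--Samuelson. As a consequence, the skein algebra does not depend on the framing variable.
\end{abstract}

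\maketitle

\section{Introduction}

There are two ways to make an associative algebra out of the curves on an oriented surface $S$. The HOMFLYPT skein algebra, introduced by Turaev \cite{Tur91}, is spanned by links in $S\times[0,1]$ and multiplies them by stacking. The Hall algebra of the Fukaya category over a finite field is spanned by objects and multiplies them by counting extensions. Resolving a crossing is the basic operation in both. Morton and Samuelson \cite{MS17} proved that the skein algebra of the torus is a specialization of the elliptic Hall algebra of \cite{BS12}. Since an elliptic curve is mirror to a torus, this led to the expectation that the skein algebra of any surface can be realized inside the Hall algebra of its Fukaya category \cite{MS17,CS20}.

Several steps in this direction have been taken. Cooper and Samuelson \cite{CS20} computed the Hall algebras of marked discs, and found a graded skein relation among certain arcs on a general surface. Haiden \cite{Hai21b} constructed a homomorphism to the Hall algebra from a different skein algebra, that of $\Z$-graded Legendrian links. He proved that it is bijective for marked discs and injective for the annulus. Rutherford related HOMFLYPT invariants to rulings of Legendrian links, in the plane \cite{Rut06} and in the annulus \cite{Rut11}. Oriented curves correspond to the $\Z/2$-graded Fukaya category, where To\"en's Hall product \cite{Toe06} diverges, and a Hall algebra that applies here was found by Gorsky and Haiden \cite{GH24}. To our knowledge, neither skein algebra was known to embed in the Hall algebra for any surface of negative Euler characteristic.

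In this paper we treat all surfaces with boundary. We borrow the method by which Bai and Fang \cite{BF22}, following Pascaleff and Sibilla \cite{PS19}, prove mirror symmetry for toric Calabi-Yau $3$-orbifolds. One computes the topological Fukaya category from a skeleton, matches the local pieces together with the finite group actions on the gluing data, and concludes that the two sides are assembled from the same diagram. Here the skein algebra takes the place of the B-model, and the finite groups are general linear groups attached to the edges of the skeleton.

\subsection{Main result}

Let $k$ be the field with $q$ elements, and put $v=\sqrt q$ and $z=v-v^{-1}$. Let $\Sk(S)$ be the HOMFLYPT skein algebra over $\C[a^{\pm1}]$ at this value of $z$, where $a$ is the framing variable. Let $\cH(S)$ be the Hall algebra of the compact $\Z/2$-graded topological Fukaya category of $S$ over $k$. Objects of this category carry local systems, which a link does not see. So, as for the torus, only part of $\cH(S)$ is relevant. It is the subspace $\cH^{\un}(S)$ cut out by unipotent representations (Definition \ref{def:un}).

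\begin{thm}\label{main}
Let $S$ be a compact connected oriented surface with non-empty boundary. Then $\cH^{\un}(S)$ is a subalgebra of $\cH(S)$, and there is an isomorphism of $\C[a^{\pm1}]$-algebras
$$\Sk(S)\cong\cH^{\un}(S)\otimes_\C\C[a^{\pm1}].$$
\end{thm}

The isomorphism is built from a presentation of $S$ as a disc with bands. It sends the core of a band to the average of the rank one local systems on that curve (Example \ref{core}). We do not compare different presentations, and we do not treat closed surfaces.

The variable $a$ appears in the defining relations of $\Sk(S)$, but not in the Hall algebra. This gives the following statement, whose second half is visible for the torus in the presentation of \cite{MS17}.

\begin{cor}
For every $a_0\in\C^*$ the algebra $\Sk(S)/(a-a_0)$ embeds in $\cH(S)$. Its isomorphism class does not depend on $a_0$.
\end{cor}
\begin{proof}
Each of these algebras is isomorphic to $\cH^{\un}(S)$.
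\end{proof}

\subsection{Proof strategy}
We begin with a disc. Legendrian fronts span a lattice at $a=\infty$ in its skein module. By Rutherford's theorem, the fiber of this lattice is a space of functions on acyclic complexes with a complete flag. Such complexes are also the local pieces of the Fukaya category. The dictionary between rulings and flags is known \cite{HR15,Hai21a,GH24}, and the idea of sending a Legendrian to a sum over its differentials is Haiden's \cite{Hai21b}.

Then we attach the bands. On the skein side this takes the trace of a bimodule over an algebra of tangles. On the Hall side it takes the trace of a bimodule over a group algebra. Both algebras are semisimple, the first for generic $a$, and this lets us identify the glued fiber at $a=\infty$ with $\cH^{\un}(S)$.

It remains to return from $a=\infty$ to the skein algebra itself. Mirror images of fronts give a second lattice, at $a=0$. The two lattices extend $\Sk(S)$ to a bundle of algebras over $\mathbb P^1$. We show that this bundle is an iterated extension of trivial bundles. Hence it is trivial, and all its fibers are isomorphic algebras.

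\subsection{Overview}
Section 2 defines the two algebras and records the linear algebra we need. Section 3 deals with the disc. Section 4 carries out the gluing and proves Theorem \ref{main}.

\section{Preliminaries}

Graded always means $\Z/2$-graded, and vector spaces over $k$ are finite-dimensional. We write $R=\C[a^{\pm1}]$ and $\K=\C(a)$. Let $\cO,\cO'\subset\K$ be the rings of functions regular at $a=\infty$ and at $a=0$ respectively.

Fix a presentation of $S$ as a disc with $n$ bands. The bands are attached along $2n$ intervals, numbered along the boundary of the disc, and the band $e$ joins the intervals $i_e<j_e$. The corresponding skeleton $\Gamma$ is a ribbon graph with one vertex and $n$ loops.

A \emph{word} is a finite sequence in $\Z/2$, and $\bar u$ is the word $u$ with every letter changed. We write $\bu=(u_e)$ for a tuple of words, one for each band, and $|\bu|$ for its total length. Let $\eps(\bu,\bu')$ be the concatenation of $2n$ \emph{blocks}, with $u_e$ as block $i_e$ and $\bar u'_e$ as block $j_e$. Put $\eps(\bu)=\eps(\bu,\bu)$.

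\subsection{Traces and lattices}
For a bimodule $E$ over an algebra $A$, put $\HH_0(A,E)=E/[A,E]$. Commutators with a set of generators of $A$ already span $[A,E]$.

\begin{lemma}\label{trace}
Let $A$ be a finite-dimensional semisimple algebra, $\eta\in A$ an idempotent, and $c$ the central idempotent generating $A\eta A$. Then $\HH_0(\eta A\eta,\eta E\eta)\to\HH_0(A,E)$ is injective, and its image is the image of $cEc$.
\end{lemma}
\begin{proof}
The target is the direct sum of $\HH_0(cA,cEc)$ and the same space for $1-c$. By Morita invariance the source maps isomorphically to the first summand.
\end{proof}

A \emph{triple} $(M,L,L')$ consists of submodules of a finite-dimensional $\K$-vector space, over $R$, $\cO$ and $\cO'$ respectively, each spanned by some $\K$-basis. This is a vector bundle on $\mathbb P^1$. We call the triple \emph{constant} if the three modules have a common basis. A morphism is a $\K$-linear map respecting all three modules, and exactness means exactness on each of them.

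\begin{lemma}\label{triples}
(1) In a constant triple, $M\cap L\cap L'$ is the $\C$-span of a common basis. The cokernel of a morphism of constant triples is a constant triple.

(2) An extension of constant triples is constant.
\end{lemma}
\begin{proof}
Since $R\cap\cO\cap\cO'=\C$, the first claim holds and morphisms have constant matrices. This gives (1).

For (2), let $(b_i)$ be a common basis of the subtriple. Lift a member of a common basis of the quotient to $m\in M$, $l\in L$ and $l'\in L'$. Write $m-l=\sum c_ib_i$ and $m-l'=\sum c_i'b_i$. Let $r_i\in R$ be the sum of the polar part of $c_i$ at $\infty$ and the polar part of $c_i'$ at $0$. Then $m-\sum r_ib_i$ is a lift lying in all three modules.
\end{proof}

\subsection{Skein algebra}
The $R$-module $\Sk(S)$ is spanned by isotopy classes of framed oriented links in $S\times[0,1]$, including the empty link. We draw them as diagrams with blackboard framing. The relations say that $L_+-L_-=zL_0$, that a positive curl equals $a$, and that a trivial circle equals $(a-a^{-1})/z$. The product $xy$ places $x$ over $y$.

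The same relations define the skein category of oriented tangles. We read tangles from left to right and number endpoints from top to bottom. Objects are words: the letter $0$ is a strand pointing right, and $1$ is a strand pointing left. Let $M(\eps)$ be the module of tangles from the empty word to $\eps$. It is the skein module of a disc.

A \emph{matching} of $\eps$ is a partition of its positions into pairs with different letters. Two pairs are \emph{interlaced} if their members alternate. A diagram in the disc is \emph{minimal} if it has no closed component, no arc crosses itself, and two arcs cross at most once. We use two standard facts; see \cite{Tur90,KM93}, and \cite{Bru17} for an account of both.
\begin{itemize}
\item[(S1)] Any choice of one minimal diagram for each matching is an $R$-basis of $M(\eps)$. A diagram with $c$ crossings is a combination of basis diagrams with at most $c$ crossings.
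\item[(S2)] Since $v$ is not a root of unity, the additive Karoubi envelope of the skein category over $\K$ is semisimple.
\end{itemize}

For a diagram $x$ with $c$ crossings, let $\omega(x)$ be $(-1)^c$ times the diagram with all crossings changed, and put $\omega(a)=-a^{-1}$. This respects the relations. It defines a semilinear involution of $M(\eps)$ and a semilinear anti-involution of $\Sk(S)$. Note that $\omega(\cO)=\cO'$.

\subsection{Topological Fukaya category}
The compact topological Fukaya category $\cF_{top}(\Gamma)$ is the category of global sections of a sheaf of dg categories on $\Gamma$ \cite{DK18}; see also \cite[Section 2]{BF22}. Its stalk at our vertex is the category of type $A_{2n-1}$, whose objects are acyclic graded complexes with a $2n$-step filtration. Restriction to the $i$-th half-edge takes the $i$-th subquotient. The two halves of an edge are glued by the shift. We use the following strict model.

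For a tuple $V=(V_e)$ of graded vector spaces, put $W=W_1\oplus\dots\oplus W_{2n}$. Here $W_{i_e}=V_e$, and $W_{j_e}$ is $V_e$ with reversed parity. Let $\hom(V,V')\subset\Hom(W,W')$ be spanned by the homogeneous maps $f$ such that
$$f(W_j)\subset\bigoplus_{i\le j}W_i'\quad\text{for all }j,\qquad f_{j_ej_e}=(-1)^{|f|}f_{i_ei_e}\quad\text{for all }e.$$

\begin{defi}
An object of $\cF(S)$ is a pair $X=(V,D)$, where $D\in\hom^1(V,V)$ satisfies $D^2=0$ and $(W,D)$ is acyclic. The complex $\hom(X,X')$ is $\hom(V,V')$ with differential $f\mapsto D'f-(-1)^{|f|}fD$. We write $\Ext^*$ for its cohomology, and put $|X|=\sum_e\dim V_e$. The object is \emph{minimal} if the diagonal blocks of $D$ vanish.
\end{defi}

This category is quasi-equivalent to $\cF_{top}(\Gamma)$. Indeed, $\hom(X,X')$ is the kernel of a surjection from the complex of filtered maps onto $\bigoplus_e\Hom(V_e,V'_e)$, so it computes the homotopy kernel. Also, every filtered complex is equivalent to one whose subquotients have zero differential, and then the gluing equivalences are isomorphisms. We write $X_D$ for $(V,D)$. A \emph{strict} isomorphism is an invertible even cocycle.

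A tuple $\bu$ gives spaces $V_e$ with ordered homogeneous bases. Then $W$ has a basis $w_1,w_2,\dots$ with parities $\eps(\bu)$. For any word $\eps$, let $\fb$ be the graded algebra of upper triangular matrices in such a basis, and $B$ its group of even units. Let $\cN(\eps)\subset\fb^1$ be the set of acyclic differentials. For $\eps=\eps(\bu)$ put
$$\fk=\fb\cap\hom(V,V),\qquad B_\bu=B\cap\fk,\qquad\cN_\bu=\cN(\eps(\bu))\cap\fk.$$
We need two numerical invariants:
$$s(D)=\dim\{b\in\fb^0: bD=Db\},\qquad\rho(X)=\mathrm{rank}\big(d:\hom^1(X,X)\to\hom^0(X,X)\big).$$
For a fixed band $e$, let $E_{pp'}\in\hom(V,V)$ be the block diagonal element given by a matrix unit of $V_e$.

\begin{lemma}\label{split}
Suppose that $D\in\cN_\bu$ has a non-zero entry in position $(p,p+1)$ of block $i_e$. Let $\bu'$ be obtained by deleting these two letters from $u_e$.
\begin{enumerate}
\item $D$ is $B_\bu$-conjugate to $D'\oplus E_{p,p+1}$, where $D'\in\cN_{\bu'}$ is unique up to $B_{\bu'}$. The second summand is a contractible object $C$.
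\item For any object $X$, the number $\rho(X\oplus C)-\rho(X)$ depends only on $C$ and on the graded dimensions of $X$.
\item There is an integer $t$ such that
\begin{align*}
s(D)+\rho(X_D)&=s(D')+\rho(X_{D'})+2t+|u'_e|+5,\\
|\Stab_{B_\bu}D|&=(q-1)\,q^{t+1}\,|\Stab_{B_{\bu'}}D'|.
\end{align*}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $\lambda$ be the entry and put $h=\lambda^{-1}E_{p+1,p}$. The odd part of $E_{p+1,p+1}\hom(V,V)E_{pp}$ is spanned by $h$, so $hDh=h$. Also $h^2=0$. Hence $Dh+hD$ is an idempotent commuting with $D$. It lies in $\fk^0$ and has the same diagonal entries as $E_{pp}+E_{p+1,p+1}$, so the two idempotents are $B_\bu$-conjugate. This splits $D$.

The differential on the four-dimensional summand is $\lambda E_{p,p+1}$, for some $\lambda\neq0$, plus a multiple of the identity matrix from block $j_e$ to block $i_e$. The latter term is removed by conjugating with an elementary matrix which adds a multiple of vector $p+1$ of block $i_e$ to vector $p$ of block $j_e$. Then we rescale $\lambda$ to $1$. The resulting object is contracted by $E_{p+1,p}$. For uniqueness, an element of $B_\bu$ intertwining two split differentials has a corner in $B_{\bu'}$ intertwining their first summands.

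(2) and (3). Consider even cocycles between a first summand $X$ and $C$, inside one of $\fb$, $\fk$ and $\hom$. A cocycle $X\to C$ is freely determined by its components along the two vectors of $C$ numbered $p$. A cocycle $C\to X$ is freely determined by its values on the two vectors numbered $p+1$. For $\fb$ and $\fk$ this uses that no basis vector of $X$ lies between $p$ and $p+1$.

Entries between different blocks contribute the same number $o$ in all three cases. Let $y$ count the letters of $u'_e$ that either follow $p+1$ and equal the $p$-th letter, or precede $p$ and equal the $(p+1)$-st letter. Entries within blocks contribute $2y$ for $\fb$, $y$ for $\fk$, and $|u'_e|$ for $\hom$. In $\hom$ all these cocycles are boundaries, as $C$ is contractible. This proves (2).

For $C$ alone one has $s=3$ and $\rho=2$. Its stabilizer has order $(q-1)q$, since in (1) a group of order $(q-1)^2q^2$ acted transitively on $(q-1)q$ differentials. Now (3) holds with $t=o+y$.
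\end{proof}

Every object admits bases in which the diagonal blocks of $D$ pair off adjacent vectors and kill the others. So by Lemma \ref{split} it is strictly isomorphic to the sum of a minimal object and some objects $C$. A homotopy equivalence between minimal objects is a strict isomorphism, because boundaries have zero diagonal blocks. Thus isomorphism classes in $H^0\cF(S)$ are strict isomorphism classes of minimal objects.

\subsection{Hall algebra}
For a cocycle $\delta\in\hom^1(Y,X)$, let $C_\delta$ be $X\oplus Y$ with differential $\left(\begin{smallmatrix}D_X&\delta\\0&D_Y\end{smallmatrix}\right)$. Up to strict isomorphism it depends only on the class of $\delta$. The next definition follows the construction of Gorsky and Haiden \cite{GH24} for odd Calabi-Yau categories. We prove the properties that we use.

\begin{defi}
The Hall algebra $\cH(S)$ has a $\C$-basis of isomorphism classes $[X]$ in $H^0\cF(S)$, and product
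$$[X]*[Y]=v^{-\dim\Ext^0(Y,X)-\dim\Ext^1(Y,X)}\sum_{\delta\in\Ext^1(Y,X)}v^{r(\delta)}[C_\delta],$$
where $r(\delta)=\rho(C_\delta)-\rho(X\oplus Y)$.
\end{defi}

This is well defined by Lemma \ref{split}(2). The number $r(\delta)$ is independent of the model: it is the total rank of the differentials from odd to even degree in the spectral sequence from $\Ext^*(X\oplus Y,X\oplus Y)$ to $\Ext^*(C_\delta,C_\delta)$. For computations we pass to the chain level, as in \cite{Bri13}. Put $\cls X=v^{\rho(X)}[X]$.

\begin{prop}\label{chain}
For any objects $X,Y$ we have
\begin{gather}
\dim\hom^0(X,Y)+\dim\hom^0(Y,X)=2|X||Y|,\label{eq:dim}\\
\cls X*\cls Y=v^{-\dim\hom^0(Y,X)-|X||Y|}\sum_{\delta\in Z^1\hom(Y,X)}\cls{C_\delta}.\label{eq:chain}
\end{gather}
In particular the product is associative.
\end{prop}
\begin{proof}
Put $A=\Hom(W_Y,W_X)$. The subspaces $\hom(Y,X)$ and $\hom(X,Y)$ are orthogonal for the supertrace pairing, since the blocks $i_e$ and $j_e$ cancel. Counting blocks shows that their dimensions are complementary in each parity. This gives \eqref{eq:dim}, and identifies the complex $A/\hom(Y,X)$ with the dual of $\hom(X,Y)$.

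Write $h^i,b^i,z^i$ for the dimensions of cohomology, boundaries and cocycles of $\hom(Y,X)$. Let $b'$ be the dimension of the even boundaries of $\hom(X,Y)$. The complex $W_X$ is a sum of $|X|$ two-dimensional acyclic complexes, and likewise for $W_Y$. So $A$ is acyclic and $\dim Z^1A=|X||Y|$. By duality, $b'$ is the dimension of the image of $Z^1A$ in $A/\hom(Y,X)$. That is, $b'=|X||Y|-z^1$.

We have $\rho(X\oplus Y)=\rho(X)+\rho(Y)+b^0+b'$, and each class in $\Ext^1$ has $v^{2b^1}$ representatives. So the exponent in \eqref{eq:chain} is
$$-(h^0+b^0+b^1)-(h^1+b^1+b')=-\dim\hom^0(Y,X)-|X||Y|.$$
This is bilinear in the graded dimensions. Hence both triple products are the same multiple of the sum over all triangular differentials extending the three given ones.
\end{proof}

Fix $V$ and put $G=\prod_e\GL(V_e^0)\times\GL(V_e^1)$. The even block triangular automorphisms of $W$ form a group $(G\times G)\ltimes U$. The two copies of $G$ act on the blocks $i_e$ and on the blocks $j_e$, and $U$ is the unipotent radical. This group acts on the set $\cD(V)$ of all odd block triangular acyclic differentials. It preserves the subset $\cD^{\min}(V)$ where the diagonal blocks vanish. For a function $f$ on $\cD(V)$ put
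$$I(f)=\sum_{D\in\cD(V)\cap\hom(V,V)}f(D)\,\cls{X_D}\in\cH(S).$$
Strict automorphisms of $V$ form the subgroup $G\ltimes U$, with $G$ embedded diagonally, and $I$ is invariant under it. Recall that an irreducible representation of a product of general linear groups is \emph{unipotent} if it has a non-zero vector fixed by a Borel subgroup.

\begin{defi}\label{def:un}
The space $\cH^{\un}(S)$ is spanned by the elements $I(f)$, for all $V$ and all $U$-invariant functions $f$ on $\cD^{\min}(V)$ that generate a sum of unipotent representations of $G\times G$.
\end{defi}

For the annulus, $\cD^{\min}(V)\cong G$ records the monodromy of a local system, and $\cH^{\un}(S)$ is spanned by the elements $I(\chi)$ for unipotent characters $\chi$.

\section{Disc Case}

In this section we describe the skein module $M(\eps)$ near $a=\infty$. A \emph{front} is a composite, starting from the empty word, of the following elementary tangles with any orientations:
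\begin{itemize}
\item the crossing $\sigma_p$ of the strands $p$ and $p+1$, with the descending strand on top;
\item the left cusp $\lc_p$, an arc creating the strands $p$ and $p+1$;
\item the right cusp $\rc_p$, which is $a^{-1}$ times an arc joining the strands $p$ and $p+1$.
\end{itemize}
The crossing is positive exactly when its two letters are equal. Let $L(\eps)\subset M(\eps)\otimes_R\K$ be the $\cO$-span of the fronts ending in $\eps$.

Let $Q(\eps)$ be the $\C$-vector space with basis the matchings of $\eps$. The elementary tangles act on these spaces. The left cusp inserts the pair $\{p,p+1\}$. The right cusp deletes this pair and multiplies by $z^{-1}$, and gives zero if the pair is absent. Finally, with $\tau_p$ the transposition,
$$\sigma_p\pi=\begin{cases}0&\text{if }\{p,p+1\}\in\pi,\\ \tau_p\pi+z\pi&\text{if }\eps_p=\eps_{p+1}\text{ and the pairs of $p$, $p+1$ are not interlaced},\\ \tau_p\pi&\text{otherwise}.\end{cases}$$
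A front $T$ thus gives a vector $\rul(T)\in Q(\eps)$. It counts the oriented normal rulings of \cite{CP05,Fuc03}, with weight $z^{\#\text{switches}-\#\text{right cusps}}$. In our normalization the HOMFLYPT theorem of Rutherford reads as follows.

\begin{thm}[\cite{Rut06}]\label{ruth}
The value in $M(\emptyset)=R$ of a closed front $T$ lies in $\C[a^{-1}]$, and its constant term is $\rul(T)$.
\end{thm}

Suppose that $\eps$ is divided into consecutive blocks. Call a matching \emph{reduced} if no pair lies within a block. We choose a front $T_\pi$ for each matching $\pi$ by induction. Take a pair $\{p<p'\}$ of $\pi$ with no other pair nested inside it, and take it within a block if $\pi$ is not reduced. Put
$$T_\pi=\sigma_{p'-1}\cdots\sigma_{p+1}\,\lc_p\,T_{\pi\setminus\{p,p'\}}.$$
This is a minimal diagram without right cusps, so the $T_\pi$ form an $R$-basis of $M(\eps)$. Each use of the term $z\pi$ in the rule above smooths a crossing. Therefore
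\begin{equation}\label{eq:tri}
\rul(T_\pi)=\pi+(\text{matchings with fewer interlaced pairs}).
\end{equation}

\begin{prop}\label{lattice}
The $T_\pi$ form an $\cO$-basis of $L(\eps)$. The assignment $T\mapsto\rul(T)$ induces isomorphisms $L(\eps)/a^{-1}L(\eps)\cong Q(\eps)$ commuting with the elementary tangles.
\end{prop}
\begin{proof}
Let $\eps$ have length $2N$. Read $T_\pi$ backwards, replacing left cusps by right cusps, and orient the result as a tangle from $\eps$ to the empty word. Composing with it and multiplying by $z^N$ gives a linear form $\varphi_\pi$ on $M(\eps)\otimes\K$.

For the scalar product in which the matchings are orthonormal, the transpose of $\sigma_p$ is $\sigma_p$ and the transpose of $\lc_p$ is $z\rc_p$. So Theorem \ref{ruth} shows that $\varphi_\pi(T)\in\cO$ for every front $T$, with value $\langle\rul(T_\pi),\rul(T)\rangle$ at $a=\infty$. By \eqref{eq:tri} the matrix $(\varphi_\pi(T_{\pi'}))$ is invertible over $\cO$. Hence $T=\sum c_\pi T_\pi$ with $c_\pi\in\cO$, and $\rul(T)=\sum c_\pi(\infty)\rul(T_\pi)$. Both claims follow.
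\end{proof}

We turn to the Fukaya side. For a matching $\pi$ define $D_\pi$ by $D_\pi w_{p'}=w_p$ and $D_\pi w_p=0$ for each pair $p<p'$. By Barannikov's normal form \cite{Bar94}, every $B$-orbit in $\cN(\eps)$ contains exactly one $D_\pi$. Call this orbit $\cN_\pi$, write $s(\pi)=s(D_\pi)$, and put
$$f_\pi=v^{s(\pi)}\,\mathbf 1_{\cN_\pi}.$$
The map $\pi\mapsto f_\pi$ identifies $Q(\eps)$ with the $B$-invariant functions on $\cN(\eps)$. Equivalently, these are invariant functions $f(D,F)$ of an acyclic differential and a $D$-stable complete graded flag of type $\eps$. Conjugation by $B$ conjugates the diagonal blocks of $D$. So for $D\in\cN_\pi$, the diagonal block on an interval vanishes exactly when $\pi$ has no pair in that interval.

The next statement is a version of results in \cite{HR15,Hai21a,GH24}. We include the proof because the normalization matters.

\begin{prop}\label{flags}
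Let $\sigma_w$ be a product of crossings in which two strands cross at most once. Let $w$ be its permutation, and $\ell$ the number of its crossings between equal letters. Then
$$(\sigma_wf)(D,F)=v^{-\ell}\sum_{F'}f(D,F'),$$
where $F'$ runs over the $D$-stable graded flags in relative position $w$ to $F$.
\end{prop}
\begin{proof}
Two flags in relative position $w$ are joined by a unique gallery whose type is a given reduced word for $w$. Its members are built from the two flags by sums and intersections, so they are graded and $D$-stable. It is therefore enough to treat one crossing $\sigma_p$.

Suppose $\eps_p\ne\eps_{p+1}$. Exactly one other graded flag differs from $F$ only at step $p$. It is $D$-stable exactly when $\{p,p+1\}$ is not a pair. Exchanging the two basis vectors does not change $\fb^0$, and so does not change $s(D)$. This proves the formula in this case.

Suppose $\eps_p=\eps_{p+1}$. All $q+1$ flags that agree with $F$ away from step $p$ are $D$-stable. Let $\pi$ be a matching in which $p$ and $p+1$ have partners $m$ and $m'$, with the two pairs interlaced. Consider the automorphism $w_{p+1}\mapsto w_{p+1}+\lambda w_p$. If $m$ and $m'$ lie on the same side of $p$, then $m<m'$, and we also let $w_{m'}\mapsto w_{m'}+\lambda w_m$. In each case we get an element of $B$ commuting with $D_\pi$.

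Hence, among the $q+1$ flags, one has matching $\pi$ and the other $q$ have matching $\pi'=\tau_p\pi$. Double counting gives $|\cN_{\pi'}|=q|\cN_\pi|$. If there are $N$ pairs, the stabilizer of $D_\pi$ has order $(1-q^{-1})^Nq^{s(\pi)}$. So $s(\pi)=s(\pi')+1$. The operator in the statement now sends $f_\pi$ to $f_{\pi'}$, and sends $f_{\pi'}$ to
$$v^{s(\pi')-1}\big(q\mathbf 1_{\cN_\pi}+(q-1)\mathbf 1_{\cN_{\pi'}}\big)=f_\pi+zf_{\pi'}.\qedhere$$
\end{proof}

Lastly we discard the tangles that turn back into a block. Let $J(\eps)\subset M(\eps)$ be spanned by the diagrams $g\circ x$, where $g$ is a tangle within one block from a strictly shorter word. Put $\overline M(\eps)=M(\eps)/J(\eps)$, and let $\overline L(\eps)$ be the image of $L(\eps)$ in $\overline M(\eps)\otimes\K$.

\begin{prop}\label{reduced}
The $T_\pi$ with $\pi$ not reduced form a basis of $J(\eps)$. The triple $(\overline M(\eps),\overline L(\eps),\omega\overline L(\eps))$ is constant, and braids within blocks induce isomorphisms between such triples.
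\end{prop}
\begin{proof}
By construction these $T_\pi$ have the form $g\circ x$. We show that they span, by induction on the number of crossings of a diagram $g\circ x$. Smoothing a crossing preserves this form, so we may change crossings freely. The matching $\pi$ of the diagram is not reduced. After making the diagram descending, it becomes a scalar multiple of a descending diagram with the same projection as $T_\pi$. That diagram again has the form $g\circ x$ and has no more crossings than before. Changing its crossings gives $T_\pi$.

So the reduced $T_\pi$ are a basis of both $\overline M$ and $\overline L$. The involution $\omega$ preserves $J$. By (S1), $\omega T_\pi$ is $\pm T_\pi$ plus an $R$-combination of basis diagrams with fewer crossings. The triple is thus an iterated extension of constant triples of rank one, and Lemma \ref{triples} applies.

Let $\sigma$ be a crossing within a block and $\sigma^-$ the opposite crossing. As maps on $\overline M$, we have $\sigma^-=\sigma-z$ if the letters are equal. If they differ then $\sigma^-=\sigma$, because the smoothing lands in $J$. So both crossings preserve $\overline L$. They also preserve $\omega\overline L$, since $\omega\sigma\omega=-\sigma^-$.
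\end{proof}

\section{General Case}

\subsection{Descent for the skein algebra}
Let $\Delta$ be the braid that performs a half twist, made of crossings $\sigma_p$, in each block $j_e$. For $x\in M(\eps(\bu))$, let $\cl(x)\in\Sk(S)$ be obtained by applying $\Delta$ and then running parallel strands through the bands. The half twist and the band both reverse the order of the strands. So the $p$-th point of block $i_e$ is joined to the $p$-th point of block $j_e$.

An elementary tangle attached to block $i_e$ can be carried through the band and through $\Delta$ to block $j_e$. A crossing $\sigma_p$ arrives as $\sigma_p$. The two branches of a cusp cross once in $\Delta$ and form a negative curl. This accounts exactly for the factor $a^{-1}$ in $\rc_p$. We obtain the \emph{sliding relations}
\begin{equation}\label{eq:slide}
\sigma_p^{(i_e)}x\sim\sigma_p^{(j_e)}x,\qquad\lc_p^{(i_e)}x\sim\rc_p^{(j_e)}x,\qquad\rc_p^{(i_e)}x\sim\lc_p^{(j_e)}x.
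\end{equation}
Here the superscript names the block, and $x\in M(\eps(\bu,\bu'))$ with $\bu,\bu'$ the source and target of the tangle on the left.

Let $\cM_N$ be the quotient of $\bigoplus_{|\bu|\le N}M(\eps(\bu))$ by the sliding relations with $|\bu|,|\bu'|\le N$. Define the $\cO$-module $\cL_N$ in the same way, with $L$ in place of $M$ throughout. Then $\cL_N\otimes\K=\cM_N\otimes\K$. The usual gluing formula for skein modules (see \cite{Coo23}) says that $\cl$ induces
$$\varinjlim\cM_N\cong\Sk(S).$$
Indeed, the skein relations are local, and a generic isotopy consists of isotopies in the disc and of slides of a crossing or a turning point through a band.

\begin{prop}\label{descent}
The modules $\cM_N$ and $\cL_N$ are free and embed in $\Sk(S)\otimes\K$. Moreover
\begin{equation}\label{eq:gr}
\cL_N/\cL_{N-1}=\Big(\bigoplus_{|\bu|=N}\overline L(\eps(\bu))\Big)\Big/\big(\sigma_p^{(i_e)}x-\sigma_p^{(j_e)}x\big),
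\end{equation}
and the triple $(\cM_N,\cL_N,\omega\cL_N)$ is constant.
\end{prop}
\begin{proof}
Let $A_N$ be the direct sum, over $|\bu|,|\bu'|\le N$, of the tensor products over $e$ of the $\K$-skein spaces of tangles $u_e\to u'_e$. This algebra is semisimple by (S2). It is generated by the identities and the elementary tangles between tuples of length at most $N$. This is because basis tangles can be chosen with all their right cusps before their left cusps, and opposite crossings are eliminated by the skein relation.

The space $E_N=\bigoplus M(\eps(\bu,\bu'))\otimes\K$ is an $A_N$-bimodule, by attaching tangles on either side of the bands. Thus $\cM_N\otimes\K=\HH_0(A_N,E_N)$. Since $A_{N-1}$ and $E_{N-1}$ are cut out by an idempotent, Lemma \ref{trace} shows that $\cM_{N-1}\otimes\K\to\cM_N\otimes\K$ is injective.

Next we compute the cokernel of $\cL_{N-1}\to\cL_N$. There the cusp relations say that every element $\lc_px$ of level $N$, with the cusp inside a block, is zero. Crossings following such a cusp in its block can be slid to the other end of the band. So the $T_\pi$ with $\pi$ not reduced are also zero. Conversely, $\lc_px$ lies in the $\cO$-span of these $T_\pi$, by Propositions \ref{lattice} and \ref{reduced}. So the cokernel is the right side of \eqref{eq:gr}. The same holds for $\cM$, with $\overline M$ in place of $\overline L$.

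By Proposition \ref{reduced}, the crossing relations form a morphism of constant triples. Its cokernel $(M_N,L_N,L_N')$ is constant by Lemma \ref{triples}. In particular the two cokernels $M_N$ and $L_N$ just computed are free. By induction $\cM_{N-1}$ and $\cL_{N-1}$ are free, so by the injectivity over $\K$ they embed in $\cM_N$ and $\cL_N$. Hence these are free too, and the first two claims follow.

The module $\cM_N$ is now the span of the diagrams passing at most $N$ times through the bands, so it is preserved by $\omega$. We have $\omega\,\cl(x)=\pm\cl(\Delta^{-1}\Delta^-\omega x)$, where $\Delta^-$ is $\Delta$ with its crossings changed. The braid $\Delta^{-1}\Delta^-$ is an automorphism of $\omega\overline L$ by Proposition \ref{reduced}. It follows that $\omega\cL_N/\omega\cL_{N-1}=L'_N$. So our triple at level $N$ is an extension of $(M_N,L_N,L_N')$ by the triple at level $N-1$. It is constant by Lemma \ref{triples} and induction.
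\end{proof}

Put $\cL=\bigcup_N\cL_N$. Let $T'$ and $T''$ be fronts ending in $\eps(\bu')$ and $\eps(\bu'')$, and put $u_e=u'_eu''_e$. Draw $T'$ above $T''$ in the plane. Let $\sigma_w$ be the shuffle, made of crossings $\sigma_p$, from $\eps(\bu')\eps(\bu'')$ to $\eps(\bu)$. Both in $\sigma_w$ and in $\Delta$, the strands of $T'$ descend past those of $T''$, and so pass over them. Therefore
\begin{equation}\label{eq:prod}
\cl(T')\,\cl(T'')=\cl\big(\sigma_w(T'\sqcup T'')\big).
\end{equation}
Thus $\cL$ is a subalgebra, and so is $\omega\cL$.

\begin{cor}\label{form}
The $\C$-algebra $\Sk^0=\Sk(S)\cap\cL\cap\omega\cL$ satisfies
$$\Sk^0\otimes_\C R\cong\Sk(S),\qquad\Sk^0\cong\cL/a^{-1}\cL.$$
\end{cor}
\begin{proof}
Both natural maps are algebra homomorphisms. They are bijective at each level $N$ by Proposition \ref{descent} and Lemma \ref{triples}(1).
\end{proof}

\begin{rem}
The proof of Corollary \ref{form} does not use the finite field. It applies to any $v\in\C^*$ that is not a root of unity. Freeness of $\Sk(S)$ as a module is due to Przytycki \cite{Prz92}.
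\end{rem}

\subsection{Comparison of gluing data}
By Proposition \ref{lattice}, the algebra $\cL/a^{-1}\cL$ is the quotient of $\bigoplus_\bu Q(\eps(\bu))$ by the sliding relations. Let
$$\kappa(\bu)=\sum_e\binom{\dim V_e^0+1}{2}+\binom{\dim V_e^1+1}{2},$$
which is the dimension of a Borel subgroup of $G$. We extend $f\in Q(\eps(\bu))$ by zero to $\cD(V)$, and define
$$\Phi(f)=\frac{v^{-\kappa(\bu)}}{|B_\bu|}\,I(f).$$
On a matching this reads
\begin{equation}\label{eq:phi}
\Phi(\pi)=v^{-\kappa(\bu)}\sum_{D\in(\cN_\pi\cap\cN_\bu)/B_\bu}\frac{v^{s(D)+\rho(X_D)}}{|\Stab_{B_\bu}D|}\,[X_D].
\end{equation}

\begin{prop}\label{welldef}
The map $\Phi$ respects the sliding relations.
\end{prop}
\begin{proof}
\emph{Crossings of equal letters.} Regard the functions on $\cD(V)$ as a $\C[G]$-bimodule through the action of $G\times G$. Invariance of $I$ under the diagonal says that $I$ kills commutators. Let $\eta\in\C[G]$ be the averaging idempotent of the upper triangular Borel subgroup. By Proposition \ref{flags}, the operators $\sigma_p^{(i_e)}$ and $\sigma_p^{(j_e)}$ are left and right multiplication by $v\,\eta\tau_p\eta$. So this relation holds.

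For the other relations we use one observation. If $\pi$ contains the pair $\{p,p+1\}$ in just one of the blocks $i_e,j_e$, then $\cN_\pi\cap\cN_\bu$ is empty and $\Phi(\pi)=0$. Indeed, these two diagonal blocks of any $D\in\cN_\bu$ agree up to sign.

\emph{Crossings of different letters.} Let $x$ in \eqref{eq:slide} be a matching. If it contains $\{p,p+1\}$ in either block, then each side is zero or is killed by the observation. Otherwise the two sides differ by exchanging two basis vectors of $V_e$ of different parity. This changes nothing in \eqref{eq:phi}.

\emph{Cusps.} Both sides have zero image unless the matching $x$ contains the pair that the right cusp removes. In the remaining case we must prove $\Phi(\pi)=z^{-1}\Phi(\pi')$. Here $\pi$ contains $\{p,p+1\}$ in both blocks, and $\pi'$ is obtained by deleting both pairs. Lemma \ref{split}(1) gives a bijection between the orbits in the two sums \eqref{eq:phi}, and it preserves $[X_D]$. We have $\kappa(\bu)=\kappa(\bu')+|u'_e|+2$. By Lemma \ref{split}(3), the ratio of corresponding terms is
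$$v^{-|u'_e|-2}\cdot\frac{v^{2t+|u'_e|+5}}{(q-1)q^{t+1}}=\frac{v}{q-1}=z^{-1}.\qedhere$$
\end{proof}

\begin{prop}\label{mult}
The map $\Phi:\cL/a^{-1}\cL\to\cH(S)$ is an algebra homomorphism.
\end{prop}
\begin{proof}
The empty link goes to the unit $[0]$. Take matchings $\pi'$ of $\eps(\bu')$ and $\pi''$ of $\eps(\bu'')$. By \eqref{eq:prod} their product is $\sigma_w(\pi'\sqcup\pi'')$. Put $N'=|\bu'|$, $N''=|\bu''|$ and $m=\dim\hom^0(V'',V')$. Let $\ell$ be the number of crossings of equal letters in $\sigma_w$. It is the dimension of the space of even maps $W'\to W''$ that strictly lower the block index.

Let $F$ be the standard flag of $W=W'\oplus W''$ for the word $\eps(\bu)$. Let $F_0$ be the flag that lists the basis of $W'$ and then that of $W''$. The graded flags in relative position $w$ to $F$ form the $B$-orbit of $F_0$, which has $q^\ell$ elements. Within each block the vectors of $W'$ come first, so the block diagonal part of $B$ fixes $F_0$. Hence this orbit is the $U$-orbit of $F_0$. As $U$ preserves $\cN_\bu$ and $\cls{X_D}$, Proposition \ref{flags} gives
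$$I(\sigma_wf_{\pi'\sqcup\pi''})=v^{\ell}\sum_Df_{\pi'\sqcup\pi''}(D,F_0)\,\cls{X_D},$$
summed over the $D\in\cN_\bu$ that preserve $F_0$.

The non-zero terms are exactly those with $D=\left(\begin{smallmatrix}D'&\delta\\0&D''\end{smallmatrix}\right)$, where
$$D'\in\cN_{\pi'}\cap\cN_{\bu'},\qquad D''\in\cN_{\pi''}\cap\cN_{\bu''},\qquad\delta\in Z^1\hom(X_{D''},X_{D'}).$$
The even cocycles in $\Hom(W'',W')$ have dimension $N'N''$, so $s(\pi'\sqcup\pi'')=s(\pi')+s(\pi'')+N'N''$. Now \eqref{eq:chain} yields
$$I(\sigma_wf_{\pi'\sqcup\pi''})=v^{\ell+m+2N'N''}\,I(f_{\pi'})*I(f_{\pi''}).$$

It remains to compare the normalizations. Put $d=\sum_e\dim\Hom^0(V'_e,V''_e)$. Then
$$|B_\bu|=q^{\ell+m}|B_{\bu'}||B_{\bu''}|,\qquad\kappa(\bu)=\kappa(\bu')+\kappa(\bu'')+d.$$
So $\Phi$ of the product equals $v^{2N'N''-m-\ell-d}\,\Phi(\pi')*\Phi(\pi'')$. Since $\ell+d=\dim\hom^0(V',V'')$, the exponent is zero by \eqref{eq:dim}.
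\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{inj}
The map $\Phi:\cL/a^{-1}\cL\to\cH(S)$ is injective, with image $\cH^{\un}(S)$.
\end{prop}
\begin{proof}
Filter $\cL/a^{-1}\cL$ by the subspaces $\cL_N/a^{-1}\cL_N$. Filter $\cH(S)$ by the size $|X|$ of a minimal representative. The map $\Phi$ preserves these filtrations.

The vectors $\rul(T_\pi)$ with $\pi$ not reduced involve only non-reduced matchings, and span them by \eqref{eq:tri}. So by \eqref{eq:gr}, the $N$-th graded piece of the source is spanned by the reduced matchings with $|\bu|=N$, subject to the crossing relations. Using crossings of different letters, we may suppose that every $u_e$ lists its zeros before its ones. There is one such tuple $\bu$ for each isomorphism class of $V$.

Fix this $\bu$. Let $E$ be the $\C[G]$-bimodule of $U$-invariant functions on $\cD^{\min}(V)$, and let $\eta$ be the Borel idempotent as before. The orbits $\cN_\pi$ with $\pi$ reduced are exactly the $B$-orbits in $\cD^{\min}(V)$. So the reduced matchings span $\eta E\eta$. The Hecke algebra $\eta\C[G]\eta$ is generated by the elements $\eta\tau_p\eta$. Hence the quotient of $\eta E\eta$ by the relations for crossings of equal letters is $\HH_0(\eta\C[G]\eta,\eta E\eta)$. Up to a non-zero scalar, $\Phi$ acts on this space as the composite
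$$\HH_0(\eta\C[G]\eta,\eta E\eta)\longrightarrow\HH_0(\C[G],E)\stackrel{I}{\longrightarrow}\cH(S).$$

The first arrow is injective by Lemma \ref{trace}, and its image is the image of the unipotent part of $E$. The middle space has a basis indexed by the $G\ltimes U$-orbits in $\cD^{\min}(V)$. These are the isomorphism classes of minimal objects on $V$, and $I$ sends each basis vector to a non-zero multiple of its class. So the second arrow is injective too. Non-isomorphic $V$ have independent images.

The sum of the spaces on the left, over all $V$ of total dimension $N$, therefore injects into the $N$-th graded piece of $\cH(S)$. It also surjects onto the $N$-th graded piece of $\cL/a^{-1}\cL$. Hence $\Phi$ is injective on graded pieces, and so injective. Finally, the spaces $\eta E\eta$ span $\cL/a^{-1}\cL$, and their images span $\cH^{\un}(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
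By Propositions \ref{mult} and \ref{inj}, the space $\cH^{\un}(S)$ is a subalgebra isomorphic to $\cL/a^{-1}\cL$. Corollary \ref{form} gives
$$\Sk(S)\cong\Sk^0\otimes R\cong(\cL/a^{-1}\cL)\otimes R\cong\cH^{\un}(S)\otimes R.\qedhere$$
\end{proof}

\begin{example}\label{core}
Let $\gamma$ be the oriented simple closed curve running once through one band. It is the closure of a single left cusp and is fixed by $\omega$, so it lies in $\Sk^0$. Here $W$ has dimension two, and a differential is a scalar $\lambda\in k^*$. The object $X_\lambda$ is $\gamma$ with a rank one local system. We have $\kappa=s=1$, $\rho=0$ and $B_\bu=k^*$. So the isomorphism of Theorem \ref{main} sends
$$\gamma\longmapsto\frac1{q-1}\sum_{\lambda\in k^*}[X_\lambda].$$
\end{example}

\begin{thebibliography}{Hai21b}

\bibitem[BF22]{BF22} Q. Bai and B. Fang, \emph{Topological Fukaya category and mirror symmetry for toric Calabi-Yau three-orbifolds}, arXiv:2204.12483.

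\bibitem[Bar94]{Bar94} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994).

\bibitem[Bri13]{Bri13} T. Bridgeland, \emph{Quantum groups via Hall algebras of complexes}, Ann. of Math. 177 (2013).

\bibitem[Bru17]{Bru17} J. Brundan, \emph{Representations of the oriented skein category}, arXiv:1712.08953.

\bibitem[BS12]{BS12} I. Burban and O. Schiffmann, \emph{On the Hall algebra of an elliptic curve, I}, Duke Math. J. 161 (2012).

\bibitem[CP05]{CP05} Yu. Chekanov and P. Pushkar, \emph{Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures}, Russian Math. Surveys 60 (2005).

\bibitem[Coo23]{Coo23} J. Cooke, \emph{Excision of skein categories and factorisation homology}, Adv. Math. 414 (2023).

\bibitem[CS20]{CS20} B. Cooper and P. Samuelson, \emph{The Hall algebras of surfaces I}, J. Inst. Math. Jussieu 19 (2020).

\bibitem[DK18]{DK18} T. Dyckerhoff and M. Kapranov, \emph{Triangulated surfaces in triangulated categories}, J. Eur. Math. Soc. 20 (2018).

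\bibitem[Fuc03]{Fuc03} D. Fuchs, \emph{Chekanov--Eliashberg invariant of Legendrian knots: existence of augmentations}, J. Geom. Phys. 47 (2003).

\bibitem[GH24]{GH24} M. Gorsky and F. Haiden, \emph{Counting in Calabi--Yau categories, with applications to Hall algebras and knot polynomials}, arXiv:2409.10154.

\bibitem[Hai21a]{Hai21a} F. Haiden, \emph{Flags and tangles}, Quantum Topol. 12 (2021).

\bibitem[Hai21b]{Hai21b} F. Haiden, \emph{Legendrian skein algebras and Hall algebras}, Math. Ann. 381 (2021).

\bibitem[HR15]{HR15} M. B. Henry and D. Rutherford, \emph{Ruling polynomials and augmentations over finite fields}, J. Topol. 8 (2015).

\bibitem[KM93]{KM93} M. Kosuda and J. Murakami, \emph{Centralizer algebras of the mixed tensor representations of quantum group $U_q(\mathfrak{gl}(n,\C))$}, Osaka J. Math. 30 (1993).

\bibitem[MS17]{MS17} H. Morton and P. Samuelson, \emph{The HOMFLYPT skein algebra of the torus and the elliptic Hall algebra}, Duke Math. J. 166 (2017).

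\bibitem[PS19]{PS19} J. Pascaleff and N. Sibilla, \emph{Topological Fukaya category and mirror symmetry for punctured surfaces}, Compos. Math. 155 (2019).

\bibitem[Prz92]{Prz92} J. Przytycki, \emph{Skein module of links in a handlebody}, in Topology '90, de Gruyter, 1992.

\bibitem[Rut06]{Rut06} D. Rutherford, \emph{The Thurston--Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond}, Int. Math. Res. Not. (2006).

\bibitem[Rut11]{Rut11} D. Rutherford, \emph{HOMFLY-PT polynomial and normal rulings of Legendrian solid torus links}, Quantum Topol. 2 (2011).

\bibitem[To\"e06]{Toe06} B. To\"en, \emph{Derived Hall algebras}, Duke Math. J. 135 (2006).

\bibitem[Tur90]{Tur90} V. Turaev, \emph{Operator invariants of tangles, and $R$-matrices}, Math. USSR-Izv. 35 (1990).

\bibitem[Tur91]{Tur91} V. Turaev, \emph{Skein quantization of Poisson algebras of loops on surfaces}, Ann. Sci. \'Ecole Norm. Sup. 24 (1991).

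\end{thebibliography}

\end{document}
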